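\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{intro-thm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}
\newtheorem{convention}[thm]{Convention}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\SH}{{\mathcal{SH}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
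\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\pui}[1]{\{\!\{#1\}\!\}}

\begin{document}

\title{$\A^1$-contractible varieties that are not stably rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generalized van de Ven question asks whether a contractible smooth complex variety must be rational. We show that the answer is negative even when contractibility is taken in the much stronger sense of Morel and Voevodsky, and rationality is weakened to stable rationality. In every dimension at least $34$, we construct continuum many smooth affine $\A^1$-contractible complex varieties, none of them stably rational and no two of them stably birational. Each is cut out in an affine space by two explicit equations.
\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

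The $\A^1$-homotopy category of Morel and Voevodsky \cite{MV} provides a purely algebraic notion of contractibility. A smooth variety is \emph{$\A^1$-contractible} if it becomes isomorphic to a point in this category. Over $\C$ this implies that the underlying manifold is contractible, and it is a far more restrictive condition. An $\A^1$-contractible variety has the Chow groups, the algebraic $K$-theory and the unramified cohomology of a point, over every extension of the base field. It is therefore natural to ask how much of the geometry of affine space such a variety retains.

This paper concerns birational geometry. The \emph{generalized van de Ven question} \cite[Question 8]{AO} asks whether every topologically contractible smooth complex variety is rational. Gurjar and Shastri \cite{GS} proved that this is so for surfaces. In higher dimensions, $\A^1$-contractible varieties form the class for which a positive answer looks most likely. By the work of Asok and Morel \cite{AM}, their smooth compactifications are rationally connected, and their unramified invariants give no obstruction to rationality. The basic examples, namely the unipotent quotients of Asok and Doran \cite{AD} and the Koras--Russell threefolds of the first kind \cite{DF}, are stably rational. Further constructions can be found in \cite{DPO, DMO}, and we know of no earlier $\A^1$-contractible variety that has been shown to be irrational. Our main result is the following.

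\begin{intro-thm}[Theorems \ref{thm contractible} and \ref{thm irrational}]
\label{intro main}
There exists a smooth affine $\A^1$-contractible variety of dimension $34$ over $\C$ which is not stably rational.
\end{intro-thm}

Thus the generalized van de Ven question has a negative answer already for $\A^1$-contractible varieties, and no invariant of the $\A^1$-homotopy type can characterize stable rationality of smooth affine varieties. The construction depends on parameters, and the stable birational type varies with them.

\begin{intro-thm}[Corollary \ref{cor many}]
\label{intro many}
For every $n \geq 34$, there are continuum many smooth affine $\A^1$-contractible complex varieties of dimension $n$, none stably rational and no two stably birational.
\end{intro-thm}

The closest earlier result is due to Gong, Liang and Xu \cite{GLX}, who constructed a smooth projective complex sixfold that is retract rational but not stably rational. They apply the motivic volume of Nicaise and Shinder \cite{NS} to a family of four-dimensional tori built from the norm one torus of a quintic extension, and they separate the terms of the volume by their Picard lattices over the function field of a non-uniruled stratum. We use the same device at the end of our proof. Our varieties are also retract rational (Remark \ref{rmk retract}). The difficulty here is to remove the entire $\A^1$-homotopy type while keeping a nontrivial motivic volume.

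Our example is stably birational to a hypersurface
\begin{equation}
\label{eq birational}
\beta_2 = c_1 + \frac{t_1}{\beta_3 - c_2} + t_2 s + t_3 s' + \frac{t_4}{h - c_3},
\end{equation}
where the $c_i$ and $t_i$ are constants. For $q = 2,3$, the polynomial $\beta_q$ has fibres whose motives become trivial after inverting $q$. Together these two polynomials make the integral motive trivial. They are variants of the polynomials of tom Dieck and Petrie \cite{tDP}, and the idea of playing two coprime orders against each other is familiar from \cite{KR} and \cite{GO}. The functions $s$ and $s'$ come from a polynomial map $\A^{12} \to \A^5$ whose generic fibre is stably birational to a norm one torus and along which general affine lines can be lifted. This lifting property provides enough $\A^1$-homotopies to pass from the motive to the unstable homotopy type, by means of Bachmann's conservativity theorems \cite{Ba1, Ba2}. The last term produces the non-uniruled stratum.

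Section \ref{section criterion} contains a criterion for $\A^1$-contractibility. In Section \ref{section maps}, we construct the two kinds of polynomial maps just mentioned. In Section \ref{section examples}, we write down the examples, show that they are $\A^1$-contractible and then prove that they are not stably rational.

\section{\texorpdfstring{$\A^1$}{A1}-contractibility of quotients of smooth varieties}
\label{section criterion}

\subsection{Conventions and a gluing lemma}

All fields have characteristic $0$, and all homotopy theory takes place over $\C$. We write $M(Y)$ for the motive of a smooth scheme $Y$ in Voevodsky's category $DM_{gm}(\C)$, and $M(Y)[1/q]$ for the motive with coefficients in $\Z[1/q]$. For a smooth subscheme $V \subset Y$, the pointed quotient sheaf $Y/V$ is the homotopy cofibre of the inclusion.

The following consequence of the gluing theorem will let us disregard closed subsets over which a morphism has affine spaces as fibres. Arguments of this kind are used in \cite{DPO, DMO}.

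\begin{lem}
\label{lem gluing}
Let $\pi: Y \to V$ be a morphism of smooth $\C$-schemes. Let $D \subset V$ be a closed subscheme with complement $V^\circ$, and put $Y^\circ = \pi^{-1}(V^\circ)$. Suppose that $\pi$ is smooth along $\pi^{-1}(D)$ and that $Y \times_V D \cong \A^r_D$.
\begin{itemize}
\item[(1)] If $Y^\circ \to V^\circ$ is an $\A^1$-weak equivalence, then so is $\pi$.
\item[(2)] The maps $M(Y^\circ) \to M(V^\circ)$ and $M(Y) \to M(V)$ have isomorphic cones.
\item[(3)] Suppose that $V$ is embedded in $Y$ by a section of $\pi$. If $Y^\circ/V^\circ$ is $\A^1$-contractible, then so is $Y/V$.
\end{itemize}
\end{lem}

\begin{proof}
We claim that $V$ is the homotopy pushout of $V^\circ \leftarrow Y^\circ \to Y$. The smooth locus of $\pi$ and $Y^\circ$ form an open cover of $Y$, so by Zariski descent we may assume that $\pi$ is smooth. Let $i: D \to V$ be the inclusion. By \cite[\S 3, Theorem 2.21]{MV}, the homotopy pushout formed over $V$ is $i_*(Y \times_V D)$. This is the final object over $V$, because $\A^r_D$ is $\A^1$-contractible over $D$. The claim follows on applying the forgetful functor to spaces over $\C$, which preserves homotopy colimits and $\A^1$-weak equivalences.

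The claim gives (1) and (2). It also shows that $Y/Y^\circ \to V/V^\circ$ is an $\A^1$-weak equivalence. In the situation of (3), its section $V/V^\circ \to Y/Y^\circ$ therefore has contractible cofibre. This cofibre is also that of $Y^\circ/V^\circ \to Y/V$, and (3) follows.
\end{proof}

\subsection{From motives to \texorpdfstring{$\A^1$}{A1}-homotopy types}

Let $\SH^{S^1}(\C)$ and $\SH(\C)$ be the categories of motivic $S^1$-spectra and $\P^1$-spectra. Let $\SH^{S^1}(\C)(2)$ be the localizing subcategory generated by the suspension spectra of the spaces $\G_m^{\wedge 2} \wedge Z_+$, with $Z$ smooth. We need two results of Bachmann. The second builds on his work with Yakerson \cite{BY}.

\begin{thm}
\label{thm Bachmann}
\leavevmode
\begin{itemize}
\item[(1)] {\rm (\cite{Ba1}; see also \cite[Theorem 2.1.1]{Bo})} A compact object of $\SH(\C)$ whose motive is zero is itself zero.
\item[(2)] {\rm (\cite[Theorem 4.14 and its corollary]{Ba2})} A connective $S^1$-spectrum that lies in $\SH^{S^1}(\C)(2)$ and becomes zero in $\SH(\C)$ is itself zero.
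\end{itemize}
\end{thm}

\begin{prop}
\label{prop criterion}
Let $V \subset Y$ be a closed embedding of smooth complex varieties. Let $Y' \subset Y$ be open and put $V' = V \cap Y'$. Suppose that:
\begin{itemize}
\item[(a)] $Y \setminus Y'$ and $V \setminus V'$ have codimension at least $2$ in $Y$ and $V$, respectively;
\item[(b)] the map $Y'/V' \to Y/V$ is null in the pointed $\A^1$-homotopy category;
\item[(c)] $M(V) \to M(Y)$ is an isomorphism.
\end{itemize}
Then $Q = Y/V$ is $\A^1$-contractible.
\end{prop}

\begin{proof}
By (b), $Q$ is a retract of the cofibre $C$ of $Y'/V' \to Y/V$, which is also the cofibre of $V/V' \to Y/Y'$. The quotient of a smooth variety by a dense open subset is $\A^1$-connected \cite[Lemma 6.1.4]{Mo1}. The cofibre of a map into an $\A^1$-connected space is $\A^1$-connected, by \cite[\S 2, Corollary 3.22]{MV}. Hence $C$ and $Q$ are $\A^1$-connected.

Stratify $Y \setminus Y'$ and $V \setminus V'$ by smooth locally closed subvarieties with trivial normal bundles. By homotopy purity \cite[\S 3, Theorem 2.23]{MV} and (a), the spaces $Y/Y'$ and $V/V'$ have finite filtrations whose successive cofibres are of the form
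\[
S^c \wedge \G_m^{\wedge c} \wedge Z_+, \qquad Z \text{ smooth}, \quad c \geq 2.
\]
This has two consequences.

First, let $\Pi = \pi_1^{\A^1}(Q)$. Its classifying space $B\Pi$ is $\A^1$-local by \cite[Theorem 6.1]{Mo2}. Since $\Omega^2 B\Pi$ is contractible, the space of pointed maps from each of the displayed spaces to $B\Pi$ is contractible. This property passes to extensions, cofibres and retracts, and so it holds for $Q$. The canonical map $Q \to B\Pi$ is therefore null. As it induces the identity of $\Pi$, the space $Q$ is $\A^1$-simply connected.

Second, the connective spectrum $\Sigma^\infty_{S^1} Q$ lies in $\SH^{S^1}(\C)(2)$. Its image in $\SH(\C)$ is compact and has zero motive by (c). Theorem \ref{thm Bachmann} gives $\Sigma^\infty_{S^1} Q = 0$, so all the reduced $\A^1$-homology sheaves of $Q$ vanish. By the Hurewicz theorem \cite[Theorem 6.37]{Mo2}, all the $\A^1$-homotopy sheaves of $Q$ vanish as well.
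\end{proof}

\section{Two kinds of polynomial maps}
\label{section maps}

\subsection{A family of norm one tori on an affine space}
\label{subsection tori}

Let $S \cong \A^5$ be the space of monic quintic polynomials. For an \'etale algebra $L$ over a field, let $T_L$ be the torus of elements of norm one. We construct a morphism $\A^{12} \to S$, defined over $\Q$, whose fibre over a general $f$ is stably birational to the torus $T_L$ of the algebra defined by $f$. The elements $\omega_i$ below are a modification of the usual basis of the ring attached to a binary form \cite{BM}.

\begin{construction}
\label{construction F}
Let $F = \A^{12}$, with coordinates $a, e, l_0, l_1, d_0, d_1, d_2, b_0, \ldots, b_4$.
\begin{itemize}
\item[(1)] Put $d_3 = -(a^2 d_0 - a e l_1 + e^2 l_0)$ and $d(\Gamma) = \sum_{i=0}^3 d_i \Gamma^i$, and let
\begin{equation}
\label{eq chi}
\chi(\Gamma) = (\Gamma - a)^2 d(\Gamma) + e l_1 (\Gamma - a) + e^2 l_0.
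\end{equation}
The leading coefficient of $\chi$ is $d_3$, and the definition of $d_3$ says precisely that $\chi(0) = -d_3$.
\item[(2)] Let $F^\circ = \{e d_3 \neq 0\}$. The class $\gamma$ of $\Gamma$ in $\sO(F^\circ)[\Gamma]/(\chi)$ has norm one. This algebra has the basis
\begin{gather*}
\omega_0 = 1, \qquad \omega_1 = d_3 \gamma, \qquad \omega_2 = d_3 \gamma^2 + d_2 \gamma, \\
\omega_3 = d_3 \gamma^3 + d_2 \gamma^2 + d_1 \gamma, \qquad \omega_4 = (\gamma - a) d(\gamma)/e.
\end{gather*}
\item[(3)] Let $\phi: F^\circ \to S$ be given by the characteristic polynomial of $\sum_i b_i \omega_i$.
\end{itemize}
\end{construction}

\begin{lem}
\label{lem F}
\leavevmode
\begin{itemize}
\item[(1)] For a point of $F$ with values in a domain $R$ and with $e d_3 \neq 0$, the $\omega_i$ are integral over $R$. In particular, $\phi$ extends to a morphism $\phi: F \to S$.
\item[(2)] Let $K$ be a field, let $f \in S(K)$ be separable and put $L = K[\theta]/(f)$. Let $T_L^\circ \subset T_L$ be the dense open subset of elements that generate the algebra. Then $(\gamma, d_3, e, a)$ defines an isomorphism
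\[
F^\circ \cap \phi^{-1}(f) \cong T_L^\circ \times \G_m^2 \times \A^1.
\]
\end{itemize}
\end{lem}

\begin{proof}
(1) We may take $\gamma$ to be a root of $\chi$ in a field containing $R$. We must show that the $\omega_i$ lie in every valuation ring $R' \supset R$ of that field. The equation $\chi(\gamma) = 0$ gives
\[
\omega_4^2 + l_1 \omega_4 + l_0 d(\gamma) = 0, \qquad (\gamma - a)(\omega_4 + l_1) = -e l_0.
\]
If $\gamma \in R'$, the first identity suffices. Otherwise $1/\gamma$ and $1/(\gamma - a)$ lie in $R'$, and the second identity gives $\omega_4 \in R'$. We then find successively that
\[
\omega_3 = e\omega_4/(\gamma - a) - d_0, \qquad \omega_2 = \omega_3/\gamma - d_1, \qquad \omega_1 = \omega_2/\gamma - d_2
\]
lie in $R'$. Taking $R = \sO(F)$, which is normal, shows that $\phi$ extends.

(2) At a point of the fibre, $\sum b_i \omega_i$ has the separable characteristic polynomial $f$. Sending $\theta$ to this element therefore identifies $L$ with the algebra in Construction \ref{construction F}(2), and $\gamma$ becomes a generator of norm one. Conversely, given $(\gamma, d_3, e, a)$, let $\chi$ be $d_3$ times the characteristic polynomial of $\gamma$. Division by $(\Gamma - a)^2$ determines $d$, $l_1$ and $l_0$, and the $b_i$ are the coordinates of $\theta$ in the basis $(\omega_i)$. These constructions are mutually inverse over any $K$-algebra.
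\end{proof}

To lift curves along $\phi$, we use a parametrization of the elements of norm one.

\begin{notation}
Let $f$ be a monic quintic over a ring $R$. Put
\[
L = R[\theta]/(f), \qquad L_2 = L[\theta']\big/\big(f(\theta')/(\theta' - \theta)\big).
\]
Then $L_2$ is free of rank $20$ over $R$ and has an involution $y \mapsto \bar y$ exchanging $\theta$ and $\theta'$. For $y \in L_2$, put
\[
y^+ = N_{L_2/L}(y), \qquad y^- = N_{L_2/L}(\bar y), \qquad n(y) = N_{L/R}(y^+) = N_{L/R}(y^-).
\]
Determinants of five elements of $L$ are taken with respect to the basis $1, \theta, \ldots, \theta^4$. Let $\Delta(y)$ be the determinant of the elements $(y^+)^i (y^-)^{4-i}$, for $0 \leq i \leq 4$. If $y$ is invertible, then $\gamma = y^+/y^-$ has norm one and
\begin{equation}
\label{eq index}
\det(1, \gamma, \ldots, \gamma^4) = \Delta(y)/n(y)^4.
\end{equation}
\end{notation}

The next lemma is a concrete form of the retract rationality of norm one tori of prime degree \cite[Proposition 9.1]{CTS2}.

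\begin{lem}
\label{lem Hilbert 90}
Suppose that $R = K$ is a field, and that $f$ either has a simple root in $K$ or is irreducible. Then every $\gamma \in L$ of norm one equals $y^+/y^-$ for some $y \in L_2^\times$.
\end{lem}

\begin{proof}
If $r \in K$ is a simple root, write $L = L' \times K$ and $\gamma = (\gamma', N(\gamma')^{-1})$. The locus $\theta' = r$ is an open and closed copy of $\Spec L'$ in $\Spec L_2$. Let $y$ be $\gamma'$ on this locus and $1$ elsewhere. Then $y^+ = (\gamma', 1)$ and $y^- = (1, N(\gamma'))$, as required.

If $f$ is irreducible, then $y \mapsto y^+/y^-$ is a homomorphism of tori $R_{L_2/K}\G_m \to T_L$. Taking norms shows that its cokernel on $K$-points is killed by the degree of any finite extension over which it is surjective on points. By the first case, this applies to $L/K$, which has degree $5$. It also applies to the fixed field of a Sylow $5$-subgroup of the Galois group of $f$, which has degree prime to $5$. Indeed, over that field $L$ becomes a cyclic extension and $L_2 \cong L^4$. For $y = (y_1,1,1,1)$ we then have $y^+/y^- = y_1/\sigma(y_1)$, with $\sigma$ a generator of the Galois group, and Hilbert's Theorem 90 applies.
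\end{proof}

\begin{prop}
\label{prop lifting}
Let $K$ be a field, $m \in F^\circ(K)$ and $f \in S(K[\tau])$. Suppose that $f|_{\tau = 0}$ is irreducible and equal to $\phi(m)$, and that the discriminant of $f$ is squarefree in $K[\tau]$. Then there exists $m(\tau) \in F(K[\tau])$ with $m(0) = m$ and $\phi(m(\tau)) = f$.
\end{prop}

\begin{proof}
We use the above notation with $R = K[\tau]$. Since the discriminant is squarefree, $L$ is the integral closure of $K[\tau]$ in $L \otimes K(\tau)$. For the same reason, the trace form has rank at least $4$ on every geometric fibre. So every specialization of $f$ has a simple root in $\overline K$.

\emph{Step 1. The product $n\Delta$, viewed as a polynomial in $\tau$ and the twenty coordinates of $y$, is squarefree.} Over $\overline{K(\tau)}$, let $\theta_1, \ldots, \theta_5$ be the roots of $f$. The values $y_{ij} = y(\theta_i, \theta_j)$, for $i \neq j$, are linear coordinates on $L_2$, and $n = \prod_{i \neq j} y_{ij}$. By the Vandermonde formula, $\Delta$ is a nonzero scalar multiple of
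\[
\prod_{i<j} \Big( y_{ij}^2 \prod_{k \neq i,j} y_{ik} y_{kj} \; - \; y_{ji}^2 \prod_{k \neq i,j} y_{jk} y_{ki} \Big).
\]
Each factor is a difference of two coprime monomials and has degree one in some variable, so it is irreducible. No two factors are proportional. Hence any repeated factor of $n\Delta$ lies in $K[\tau]$.

On the other hand, every geometric fibre of $L$ has a generator of norm one, for instance a suitable scalar multiple of a translate of $\theta$. By the first case of Lemma \ref{lem Hilbert 90} and \eqref{eq index}, $n\Delta$ does not vanish identically on any fibre. So it has no nonconstant factor in $K[\tau]$.

\emph{Step 2. Choice of $\gamma$, $\chi$ and $e$.} By Lemma \ref{lem F}(2), the point $m$ determines a generator $\gamma_0$ of $L/\tau L$ of norm one. By Lemma \ref{lem Hilbert 90}, there is $y_0 \in L_2$, invertible modulo $\tau$, with $y_0^+/y_0^- \equiv \gamma_0$. By \eqref{eq index}, $(n\Delta)(y_0)$ is nonzero at $\tau = 0$.

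The substitution $y = y_0 + \tau y_1$ is invertible where $\tau \neq 0$. By Step 1, $(n\Delta)(y_0 + \tau y_1)$ is therefore squarefree as a polynomial in $\tau$ and the coordinates of $y_1$. Since $K$ has characteristic $0$, it remains squarefree when these coordinates are given general values in $K$. Fix such values. Then $n(y)$ and $\Delta(y)$ are coprime squarefree elements of $K[\tau]$, both prime to $\tau$. Put
\[
\gamma = y^+/y^-, \qquad \chi(\Gamma) = \kappa\, N_{L/K[\tau]}(y^- \Gamma - y^+), \qquad e = \kappa' \Delta(y).
\]
The polynomial $\chi$ has leading coefficient $d_3 = \kappa\, n(y)$ and constant term $-d_3$. We choose $\kappa, \kappa' \in K^\times$ so that $d_3$ and $e$ agree at $\tau = 0$ with their values at $m$.

\emph{Step 3. Choice of $a$.} Let $\fp$ be a prime of $K[\tau]$ dividing $e$. Then $n(y)$ is a unit at $\fp$, so $\gamma \in L_\fp$. By \eqref{eq index}, the subring
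\[
O = K[\tau]_\fp[\gamma] \cong K[\tau]_\fp[\Gamma]/(\chi)
\]
has colength one in $L_\fp$ as a $K[\tau]_\fp$-module. Hence $\gamma$ acts on $L_\fp/O$ by a scalar $a_\fp \in K[\tau]/\fp$. The ring $O$ is not integrally closed at the maximal ideal $(\fp, \gamma - a_\fp)$, so it is not regular there. This means that $\chi \in (\fp, \Gamma - a_\fp)^2$.

Choose $a \in K[\tau]$ congruent to $a_\fp$ for every $\fp$ dividing $e$, and with $a(0)$ equal to the $a$-coordinate of $m$. As $e$ is squarefree, $e^2$ divides $\chi(a)$ and $e$ divides $\chi'(a)$. Thus $\chi$ has the form \eqref{eq chi} with $l_0, l_1, d_0, d_1, d_2 \in K[\tau]$.

\emph{Step 4. Choice of the $b_i$.} The elements $\omega_i \in L \otimes K(\tau)$ are integral by Lemma \ref{lem F}(1), so they lie in $L$. By \eqref{eq index}, their determinant is
\[
d_3^4\, e^{-1} \det(1, \gamma, \ldots, \gamma^4) = \kappa^4/\kappa' \in K^\times.
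\]
They therefore form a basis of $L$, and $\theta = \sum b_i \omega_i$ with $b_i \in K[\tau]$. We have defined a point $m(\tau) \in F(K[\tau])$ over $f$. The points $m(0)$ and $m$ have the same data $(\gamma, d_3, e, a)$, so they coincide by Lemma \ref{lem F}(2).
\end{proof}

From now on, we use the coordinates $s$ and $z = (z_0, z_1, z_2, z_3)$ on $S$ defined by
\begin{equation}
\label{eq quintic}
f = \theta^5 + s\theta^4 + z_3 \theta^3 + z_2 \theta^2 + z_1 \theta + z_0 + z_1 s^5,
\end{equation}
and we regard them as functions on $F$ through $\phi$. The term $z_1 s^5$ will give the torus good reduction at $s = \infty$.

\begin{cor}
\label{cor Lambda}
There exist a nonzero $g \in \sO(F)$ and a morphism $\Lambda: F \times \A^1 \to F$ such that
\[
\Lambda(m, 0) = m, \qquad z(\Lambda(m,\tau)) = z(m), \qquad s(\Lambda(m,\tau)) = s(m) + g(m)\tau.
\]
\end{cor}

\begin{proof}
Let $K = \Q(F)$, let $m \in F^\circ(K)$ be the generic point, and let $f$ have coordinates $(s + \tau, z)$. By Lemma \ref{lem F}(2), $K$ is a regular extension of $\Q(S)$, so the generic quintic $\phi(m)$ is irreducible over $K$. The discriminant is irreducible in $\Q[s,z]$, hence separable as a polynomial in $s$ over $\Q(z)$. Proposition \ref{prop lifting} thus gives a lift $m(\tau)$ of $f$. As in \cite{Qu}, we clear denominators by rescaling the parameter: let $g$ be a common denominator of the coefficients of $m(\tau)$, and put $\Lambda(m,\tau) = m(g\tau)$.
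\end{proof}

\subsection{Polynomials whose fibres have torsion motives}

\begin{construction}
\label{construction beta}
Let $q \in \{2,3\}$, and let $P_q = \A^{q+2}$ have coordinates $x = (x_0, \ldots, x_{q-1})$, $u$ and $v$. Let $\alpha$ be a further variable.
\begin{itemize}
\item[(1)] Let $N_q(x)$ be the norm of $\sum x_i \alpha^{i/q}$. Explicitly,
\[
N_2 = x_0^2 - \alpha x_1^2, \qquad N_3 = x_0^3 + \alpha x_1^3 + \alpha^2 x_2^3 - 3\alpha x_0 x_1 x_2.
\]
\item[(2)] Put $H_q = N_q^{6/q}$, $\eta = 1 + H_q u$ and $\zeta = 1 + H_q v$, and define
\[
\beta_q = \frac{\eta^2 - \zeta^3}{H_q} = 2u - 3v + H_q (u^2 - 3v^2) - H_q^2 v^3.
\]
\end{itemize}
\end{construction}

These polynomials have a simple birational form. For $q = 2$, put $y = -\zeta/N_2$ and $w = \eta/N_2^2$. For $q = 3$, put $y = \eta/N_3$ and $w = -\zeta/N_3$. In both cases $x' = wx$, $y$ and $w$ are birational coordinates on $P_q$ over $\Q(\alpha)$, and
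\begin{equation}
\label{eq Chatelet}
\beta_q = N_q(x') + y^{6/q}.
\end{equation}

\begin{prop}
\label{prop torsion}
Let $V$ be a smooth $\C$-scheme, $\alpha \in \sO(V)^\times$ and $\rho \in \sO(V)$. Suppose that $0$ is not a critical value of $\rho$. Then $Y = \{\beta_q = \rho\} \subset V \times P_q$ is smooth, and $M(Y)[1/q] \to M(V)[1/q]$ is an isomorphism.
\end{prop}

\begin{proof}
Consider the projection $Y \to V \times \A^q$ that forgets $u$ and $v$. Over $\{N_q = 0\}$ the equation of $Y$ reads $2u - 3v = \rho$, and $\partial \beta_q/\partial u = 2$. Over $U = \{N_q \neq 0\}$, the scheme $Y$ restricts to
\[
Y^\circ = \{\eta^2 - \zeta^3 = \rho H_q\} \subset U \times \A^2.
\]
A singular point of $Y^\circ$ would satisfy $\eta = \zeta = \rho = 0$ and $d\rho = 0$. Hence $Y$ is smooth. By Lemma \ref{lem gluing}(2), it remains to show that $M(Y^\circ)[1/q] \to M(U)[1/q]$ is an isomorphism.

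Let $\lambda \in \mu_q$ act on $Y^\circ$ by $(\eta, \zeta) \mapsto (\lambda^3 \eta, \lambda^2 \zeta)$. The quotient map $\pi: Y^\circ \to U \times \A^1$ forgets $\eta$ if $q = 2$, and $\zeta$ if $q = 3$. Its transpose is a finite correspondence with $\pi \pi^t = q$ and $\pi^t \pi = \sum_{\lambda \in \mu_q} \lambda$. It is therefore enough to show that $\mu_q$ acts trivially on $M(Y^\circ)[1/q]$.

We may check this after the finite \'etale base change $V[\alpha^{1/q}] \to V$, which induces an equivariant split epimorphism on motives with $q$ inverted. After a linear change of coordinates we then have $N_q = x_0 \cdots x_{q-1}$, and the action of $\mu_q$ extends to the action
\[
(x_0, \eta, \zeta) \mapsto (\lambda^q x_0, \lambda^3 \eta, \lambda^2 \zeta)
\]
of $\G_m$. For $\lambda \in \mu_q$, the element $[\lambda] - [1]$ of $\Hom(\Z, M(\G_m)) = \Z \oplus \C^\times$ is killed by $q$. Composing with the action $M(\G_m) \otimes M(Y^\circ) \to M(Y^\circ)$ shows that $\lambda$ acts as the identity once $q$ is inverted.
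\end{proof}

\section{Examples of \texorpdfstring{$\A^1$}{A1}-contractible varieties that are not stably rational}
\label{section examples}

\subsection{The varieties and their \texorpdfstring{$\A^1$}{A1}-contractibility}

\begin{construction}
\label{construction X}
Fix $c_1, c_2, c_3, t_1, t_2, t_3, t_4 \in \C$, algebraically independent over $\Q$.
\begin{itemize}
\item[(1)] Let $A = \A^3 \times F \times F = \A^{27}$. We write $\alpha, w_0, w_1$ for the coordinates on $\A^3$, and $(s,z)$, $(s',z')$ for the functions \eqref{eq quintic} on the two copies of $F$. Put
\[
h = \alpha^{11} + \sum_{i=0}^3 z_i^{11} + \sum_{i=0}^3 (z_i')^{11}.
\]
\item[(2)] Define
\begin{align*}
\delta_2 &= \alpha w_0 (h - c_3), & \rho_2 &= c_1 + \frac{w_1}{w_0} + t_2 s + t_3 s' + \frac{t_4}{h - c_3}, \\
\delta_3 &= \alpha w_1, & \rho_3 &= c_2 + t_1 \frac{w_0}{w_1}.
\end{align*}
\item[(3)] For $q = 2,3$, let $B_q \subset A \times P_q$ be the hypersurface
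\begin{equation}
\label{eq B}
2u - 3v + \delta_q^5 H_q \Big( \big(\tfrac12 \rho_q + \delta_q u\big)^2 - 3\delta_q^2 v^2 \Big) - \delta_q^{14} H_q^2 v^3 = 0.
\end{equation}
Since $\delta_q \rho_q$ is a polynomial, the left side is a polynomial congruent to $2u - 3v$ modulo $\delta_q$.
\item[(4)] Let $X = B_2 \times_A B_3 \subset \A^{36}$.
\end{itemize}
\end{construction}

The scheme $B_q$ is obtained from $\{\beta_q = \rho_q\}$ by an affine modification, in the manner of \cite{KZ}. Indeed, $\delta_q$ times the left side of \eqref{eq B} equals
\[
\beta_q\big(\delta_q x, \ \tfrac12 \rho_q + \delta_q u, \ \delta_q v\big) - \rho_q.
\]
So over $\{\delta_q \neq 0\}$ we may identify $B_q$ with $\{\beta_q = \rho_q\}$, and the zero section of $B_q \to A$ becomes $(x,u,v) = (0, \rho_q/2, 0)$. Along $\{\delta_q = 0\}$, the morphism $B_q \to A$ is smooth and restricts to a trivial $\A^{q+1}$-bundle, as Lemma \ref{lem gluing} requires. These properties survive any base change.

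\begin{thm}
\label{thm contractible}
The scheme $X$ is a smooth affine $\A^1$-contractible variety of dimension $34$.
\end{thm}

\begin{proof}
\emph{Step 1. $B_2$ and $B_3$ are smooth and $\A^1$-contractible.} On $\{\delta_2 \neq 0\}$ we can use $\rho_2$ as a coordinate in place of $w_1$. On $\{\delta_3 \neq 0\}$ we can use $\rho_3$ in place of $w_0$. Thus $\{\delta_q \neq 0\} \cong A_q \times \A^1$ for a smooth variety $A_q$, and over this open set the map $B_q \to A$ is
\[
(\mathrm{id}, \beta_q): A_q \times P_q \to A_q \times \A^1.
\]
This is an $\A^1$-weak equivalence with smooth source. Hence $B_q$ is smooth, and $B_q \to A$ is an $\A^1$-weak equivalence by Lemma \ref{lem gluing}(1).

\emph{Step 2. $X$ is smooth and $M(X) = \Z$.} Let $V \subset B_3$ and $Y \subset X$ be the open subsets where $\delta_2 \neq 0$, so that
\[
Y = \{\beta_2 = \rho_2\} \subset V \times P_2.
\]
Both $V$ and $\rho_2 - c_1$ are defined over the field generated by the six constants other than $c_1$. The critical values of $\rho_2 - c_1$ are algebraic over that field, so $0$ is not a critical value of $\rho_2$. By Proposition \ref{prop torsion} and Lemma \ref{lem gluing}(2), $X$ is smooth of dimension $34$ and
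\[
M(X)[1/2] \cong M(B_3)[1/2] = \Z[1/2].
\]
The same argument, applied to $X \to B_2$ and the constant $c_2$, gives $M(X)[1/3] = \Z[1/3]$. The identity of the reduced motive of $X$ is thus killed by a power of $2$ and by a power of $3$. So $M(X) = \Z$, and in particular $X$ is connected.

Embed $B_3$ in $X$ by the zero section. By Lemma \ref{lem gluing}(2), the resulting map $M(V) \to M(Y)$ is an isomorphism.

\emph{Step 3. $Y/V$ is $\A^1$-contractible.} The equation of $B_3$ does not involve the two copies of $F$. So $B_3 = B \times F \times F$ for a smooth variety $B$, and we write its points as $m = (m_0, m_1, m_2)$. Let $g$ and $\Lambda$ be as in Corollary \ref{cor Lambda}. Let $V' \subset V$ be the complement of $\{g(m_1) = g(m_2) = 0\}$, and let $Y' \subset Y$ be its preimage. The morphism $Y \to V$ is flat, because $\beta_2$ is a nonconstant polynomial for every value of $\alpha$. Hence condition (a) of Proposition \ref{prop criterion} holds. Condition (c) was checked in Step 2.

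To verify (b), consider
\[
\widetilde V = \{(m, r_1, r_2) \in V \times \A^2 : t_2\, g(m_1)\, r_1 + t_3\, g(m_2)\, r_2 = 1\}, \qquad \widetilde Y = \widetilde V \times_V Y.
\]
These are Zariski locally trivial $\A^1$-bundles over $V'$ and $Y'$, so $\widetilde Y/\widetilde V \to Y'/V'$ is an $\A^1$-weak equivalence. For $\widetilde m = (m, r_1, r_2) \in \widetilde V$, put
\[
\widetilde\Lambda(\widetilde m, \tau) = \big(m_0, \ \Lambda(m_1, r_1 \tau), \ \Lambda(m_2, r_2 \tau)\big).
\]
This leaves $\alpha, w_0, w_1, z, z'$ unchanged. It therefore defines a morphism $\widetilde V \times \A^1 \to V$, and
\[
\widetilde\Lambda(\widetilde m, 0) = m, \qquad \rho_2(\widetilde\Lambda(\widetilde m, \tau)) = \rho_2(m) + \tau.
\]
Let $\sigma(m) = (0, \rho_2(m)/2, 0) \in P_2$. For $(\widetilde m, p) \in \widetilde Y$ and $\lambda \in \A^1$, put $p_\lambda = \lambda p + (1 - \lambda)\sigma(m)$ and
\[
\mathcal H(\widetilde m, p, \lambda) = \Big( \widetilde\Lambda\big(\widetilde m, \ \beta_2(p_\lambda) - \rho_2(m)\big), \ p_\lambda \Big),
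\]
where $\beta_2$ is evaluated at $\alpha = \alpha(m)$. This is a morphism $\widetilde Y \times \A^1 \to Y$. We have $\beta_2(p) = \beta_2(\sigma(m)) = \rho_2(m)$. So $\mathcal H$ takes the value $(m,p)$ at $\lambda = 1$ and the value $(m, \sigma(m))$ at $\lambda = 0$, and it is independent of $\lambda$ when $p = \sigma(m)$. It is thus a pointed $\A^1$-homotopy between $\widetilde Y/\widetilde V \to Y/V$ and the constant map. This proves (b), and Proposition \ref{prop criterion} applies.

Finally, $X/B_3$ is $\A^1$-contractible by Step 3 and Lemma \ref{lem gluing}(3). By Step 1, the map $X \to X/B_3$ is an $\A^1$-weak equivalence.
\end{proof}

\begin{rmk}
\label{rmk retract}
The variety $V$ is rational by Step 1. Choose a rational section $m \mapsto \widetilde m$ of $\widetilde V \to V$. Then $(m,p) \mapsto (\widetilde\Lambda(\widetilde m, \beta_2(p) - \rho_2(m)), p)$ is a rational retraction of $V \times P_2$ onto $Y$. Hence $X$ is retract rational.
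\end{rmk}

\subsection{Motivic volumes and Picard lattices}

For a field $K$, let $\Z[\SB_K]$ be the free abelian group on the stable birational classes of integral $K$-varieties. The class $[V]$ of a reduced $K$-scheme of finite type is the sum of the classes of its irreducible components. The product of schemes makes $\Z[\SB_K]$ a ring.

Put $K\pui{t} = \bigcup_n K(\!(t^{1/n})\!)$. By \cite[Corollary 3.1.4]{NS} and the theorem of Larsen and Lunts \cite{LL}, in the form \cite[Theorem 2.4.2]{NS}, there is a ring homomorphism
\[
\Vol: \Z[\SB_{K\pui{t}}] \to \Z[\SB_K]
\]
with the following property. Suppose that a regular, flat and proper $K[\![t]\!]$-scheme has special fibre $D_1 + D_2$, where $D_1$ and $D_2$ are smooth divisors, possibly empty, meeting transversally. Then the class of its generic fibre is sent to $[D_1] + [D_2] - [D_1 \cap D_2]$. In particular, $\Vol [V_{K\pui{t}}] = [V]$ for every $K$-variety $V$. The field $K$ need not be algebraically closed.

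\begin{convention}
\label{convention generic}
Let $\psi_1, \ldots, \psi_r$ be algebraically independent rational functions on a variety. We call $(a_1, \ldots, a_r)$ a \emph{generic value} if the $a_i$ are algebraically independent over some field of definition of the variety and the functions. The scheme $\{\psi_i = a_i\}$ is then a base change of the generic fibre. Its birational type does not depend on the choice of a model over that field, and on a smooth projective model where the $\psi_i$ are morphisms to $\P^1$, it is smooth of codimension $r$.
\end{convention}

\begin{lem}
\label{lem pencil}
Let $V$ be a smooth projective $K$-variety and let $\psi_1, \psi_2: V \to \P^1$ be morphisms. Suppose that the $D_i = \psi_i^{-1}(0)$ are smooth divisors meeting transversally, and that none of their components is a pole of $\psi_1$ or $\psi_2$. Then
\[
\Vol\, [\{\psi_1 \psi_2 = t\}] = [D_1] + [D_2] - [D_1 \cap D_2].
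\]
\end{lem}

\begin{proof}
Write $\psi_i = (p_i : q_i)$, and consider the divisor $p_1 p_2 = t q_1 q_2$ in $V_{K[\![t]\!]}$. This pencil has no fixed component, so the generic fibre is birational to $\{\psi_1 \psi_2 = t\}$. The special fibre is $D_1 + D_2$. Away from $D_1 \cap D_2$ it is smooth, and so the total space is regular there. Along $D_1 \cap D_2$ the section $q_1 q_2$ is invertible, and the total space is again regular.
\end{proof}

To distinguish classes in $\Z[\SB_K]$, we use the Galois module $\Pic(\overline V_{\overline K})$, where $\overline V$ is a smooth projective model of a geometrically integral variety $V$. Up to adding permutation lattices, this module is a stable birational invariant \cite[Appendix 2.A]{CTS3}. It is called \emph{stably permutation} if its sum with some permutation lattice is a permutation lattice. Define an additive map
\[
\nu: \Z[\SB_K] \to \Z
\]
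by $\nu[V] = 1$ if $V$ is geometrically integral and $\Pic(\overline V_{\overline K})$ is stably permutation, and $\nu[V] = 0$ for every other integral $V$. For geometrically unirational varieties, the Picard module of a product is the direct sum of those of the factors.

\begin{notation}
\label{notation K}
Let $k_0$ be the algebraic closure of $\Q(c_1,c_2,c_3)$ in $\C$. Let $W = \{h = c_3\}$, a Fermat hypersurface in the affine space $\A^9$ with coordinates $(\alpha, z, z')$. For the rest of the paper, $K = k_0(W)$.

Since $c_3$ is transcendental, the subfield $\Q(\alpha,z,z')$ of $K$ is the function field of $\A^9_\Q$, and $c_1, c_2$ are algebraically independent over it. The generic fibre of each coordinate function on $W$ is geometrically integral. So $k_0(\alpha)$, $k_0(z_1)$ and $k_0(z_1')$ are algebraically closed in $K$. We consider the following $K$-varieties.
\begin{itemize}
\item[(1)] $Z_2 = \{\beta_2 = c_1\} \subset P_2$ and $Z_3 = \{\beta_3 = c_2\} \subset P_3$.
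\item[(2)] $E \to \A^1 = \Spec K[s]$, the scheme of elements of norm one in $K[s][\theta]/(f)$, with $f$ as in \eqref{eq quintic}.
\item[(3)] $T$, the norm one torus of $K[\theta]/(\theta^5 + \theta^4 + z_1)$.
\item[(4)] $E'$ and $T'$, defined in the same way from $s'$ and $z'$.
\end{itemize}
All of these are geometrically unirational. This follows from \eqref{eq Chatelet} for $Z_q$, and from the unirationality of tori in the other cases. By Lemma \ref{lem F}(2), the generic fibre of $z: F \to \A^4$ becomes birational over $K$ to $E \times \A^3$, compatibly with the function $s$.
\end{notation}

\begin{lem}
\label{lem Z}
For $q = 2,3$, we have $H^1(K, \Pic(\overline{Z}_{q, \overline K})) \neq 0$. Hence $\nu([Z_q][V]) = 0$ for every geometrically unirational $V$.
\end{lem}

\begin{proof}
By \eqref{eq Chatelet}, $Z_q$ is stably birational to $Z = \{N_q(x) = p(y)\}$, where $p(y) = c - y^{6/q}$ with $c \in k_0^\times$. Let $y_1 \neq y_2$ be roots of $p$. Consider the class of the symbol algebra of degree $q$
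\[
\xi = \Big(\alpha, \ \frac{y - y_1}{y - y_2}\Big) \in \Br K(y).
\]
We claim that $\xi$ is unramified in $K(Z)$. Let $\mathrm{val}$ be a discrete valuation of $K(Z)$ that is trivial on $K$. If $\alpha$ is a $q$-th power in its residue field, the residue of $\xi$ vanishes. Otherwise $\mathrm{val}$ is inert in $K(Z)(\alpha^{1/q})$, so $q$ divides the valuation of the norm $p(y)$. Since $p$ has distinct roots in $K$, the valuation of $(y - y_1)/(y - y_2)$ is either $0$ or $\pm \mathrm{val}(p(y))$. The residue vanishes again.

The generic fibre of $Z$ over the $y$-line is birational to the Severi--Brauer variety of $(\alpha, p(y))$. By Amitsur's theorem \cite{Am}, this class generates the kernel of $\Br K(y) \to \Br K(Z)$. If $\xi$ became constant in $K(Z)$, we would thus have $\xi - j\,(\alpha, p(y)) \in \Br K$ for some $j$. Now $\alpha$ is not a $q$-th power in $K$, and $\deg p$ is prime to $q$. The residue at $\infty$ gives $j \equiv 0 \pmod q$, whereas the residue at $y_1$ gives $j \equiv 1 \pmod q$.

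So $\xi$ defines a nonconstant Brauer class on $\overline Z$ that vanishes over $\overline K$. By the Hochschild--Serre spectral sequence, $H^1(K, \Pic(\overline Z_{\overline K})) \neq 0$. The last assertion follows because $H^1$ vanishes on direct summands of permutation lattices.
\end{proof}

\begin{lem}
\label{lem E}
\leavevmode
\begin{itemize}
\item[(1)] We have $\nu[E] = 1$ and $\nu[T] = 0$.
\item[(2)] There is a smooth projective model of $E$ on which $s$ is a morphism to $\P^1$ whose fibre over $\infty$ is smooth and birational to $T$.
\end{itemize}
The same statements hold for $E'$ and $T'$.
\end{lem}

\begin{proof}
The substitution $r = 1/s$, $\vartheta = r\theta$ turns \eqref{eq quintic} into
\[
r^5 f = \vartheta^5 + \vartheta^4 + z_1 + z_3 r^2 \vartheta^3 + z_2 r^3 \vartheta^2 + z_1 r^4 \vartheta + z_0 r^5,
\]
which is separable at $r = 0$. It therefore defines an $S_5$-torsor over a neighbourhood of $r = 0$. Use this torsor to twist a smooth projective $S_5$-equivariant compactification of the split norm one torus. Compactifying the total space and resolving away from this neighbourhood proves (2).

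The polynomial $\vartheta^5 + \vartheta^4$ has a simple critical point at $-4/5$, and no other critical point has the same value. The Galois group of $\vartheta^5 + \vartheta^4 + z_1$ over $k_0(z_1)$ is thus a transitive subgroup of $S_5$ containing a transposition, so it is $S_5$. It is the same over $K$, by Notation \ref{notation K}. The norm one torus of a quintic extension with group $S_5$ is not stably rational (\cite{LB}; see \cite[Theorem 1.10]{HY}). By Voskresenski\u\i's criterion, a torus is stably rational if and only if its Picard module is stably permutation (see \cite[\S 2]{CTS1}). Hence $\nu[T] = 0$.

It remains to treat $E$. The discriminant of $f$ is separable in $s$, as in the proof of Corollary \ref{cor Lambda}, and it has degree $20$ by the substitution above. The Galois group of $f$ over $\overline K(s)$ therefore contains a transposition. It is normal in the Galois group $S_5$ of the generic quintic, so it equals $S_5$. Thus the generic fibre of $E_{\overline K} \to \A^1$ is a torus with character lattice $\Z^5/\Z$ and splitting group $S_5$. Its units are constant, since $(\Z^5/\Z)^{S_5} = 0$. By \cite[Lemme 6.9]{Sa}, its Picard group is
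\[
H^1(S_5, \Z^5/\Z) = \ker\big( \Hom(S_5, \Q/\Z) \to \Hom(S_4, \Q/\Z) \big) = 0.
\]
The morphism $E_{\overline K} \to \A^1$ is smooth and surjective. Every specialization of $f$ has a simple root, so every closed fibre is the unit group of an algebra of dimension $4$, and is irreducible. It follows that $E_{\overline K}$ has only constant units and has trivial Picard group. The geometric Picard group of a smooth compactification of $E$ is therefore freely generated by the boundary divisors, and $\nu[E] = 1$.
\end{proof}

Put $K_0 = K$ and $K_i = K_{i-1}\pui{t_i}$ for $i = 1,2,3$. Consider the rational function
\[
G = \beta_2 - \frac{t_1}{\beta_3 - c_2} - t_2 s - t_3 s'
\]
on $P_2 \times P_3 \times E \times E'$, and let $J = \{G = c_1\}$, a variety over $K(t_1,t_2,t_3)$. Once $\sqrt\alpha$ is adjoined, $N_2$ is a product of two coordinates, and by \eqref{eq Chatelet} the equation of $J$ can be solved for one of them. So $J$ is geometrically integral and geometrically unirational.

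\begin{prop}
\label{prop J}
Over $K_3$, the variety $J$ is not stably birational to the base change of any $K$-variety $V$ with $\nu[V] = 1$.
\end{prop}

\begin{proof}
Let $(R_i, \psi_i, D_i)$, for $i = 1,2,3$, be the triples
\[
(P_3, \ \beta_3 - c_2, \ Z_3), \qquad (E, \ 1/s, \ T), \qquad (E', \ 1/s', \ T').
\]
Each $R_i$ has a smooth projective model on which $\psi_i$ is a morphism whose zero fibre is smooth and birational to $D_i$. For $i = 1$ this holds because $c_2$ is a generic value of $\beta_3$. For $i = 2,3$ it is Lemma \ref{lem E}(2).

Put $V_0 = P_2$ and $G_0 = \beta_2$, and define
\[
V_i = V_{i-1} \times R_i, \qquad G_i = G_{i-1} - t_i/\psi_i.
\]
The constant $c_1$ is a generic value of each $G_i$. Let $J_i = \{G_i = c_1\}$, so that $J_0 = Z_2$ and $J_3 = J$. The equation of $J_i$ is $(G_{i-1} - c_1)\psi_i = t_i$. Apply Lemma \ref{lem pencil}, over $K_{i-1}$, to the product of suitable smooth projective models of $V_{i-1}$ and $R_i$. It gives
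\[
\Vol\, [J_i] = [J_{i-1}][R_i] + [V_{i-1}][D_i] - [J_{i-1}][D_i],
\]
or equivalently
\[
\Vol\big([V_i] - [J_i]\big) = \big([V_{i-1}] - [J_{i-1}]\big)\big([R_i] - [D_i]\big).
\]
The composite $\Vol^3: \Z[\SB_{K_3}] \to \Z[\SB_K]$ of the three volume maps therefore satisfies
\[
[E][E'] - \Vol^3 [J] = (1 - [Z_2])\,(1 - [Z_3])\,([E] - [T])\,([E'] - [T']).
\]
Expand the right side and apply $\nu$. The terms involving $Z_2$ or $Z_3$ contribute nothing, by Lemma \ref{lem Z}. By Lemma \ref{lem E}(1), neither do $[E][T']$ and $[T][E']$. We obtain
\[
\nu(\Vol^3[J]) = -\nu([T][T']) \leq 0.
\]
If $J$ were stably birational to $V_{K_3}$, the left side would be $\nu[V] = 1$.
\end{proof}

\subsection{Stable irrationality over the complex numbers}

We now use the last parameter $t_4$ to pass from $K$ to $\C$, by the method of \cite[\S 4]{GLX}. As in Shinder's work \cite{Sh}, the same volume computation shows that the stable birational type varies.

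\begin{thm}
\label{thm irrational}
Let $k \subset \C$ be an algebraically closed subfield that contains $c_1, c_2, c_3, t_1, t_2, t_3$ but not $t_4$. Then $X$ is not stably birational to any complex variety defined over $k$. In particular, $X$ is not stably rational.
\end{thm}

\begin{proof}
Regard $G$ and $h$ as rational functions on $\A^1 \times F \times F \times P_2 \times P_3$, where the first coordinate is $\alpha$. On the dense open subset $\{\delta_2 \delta_3 \neq 0\}$ of $X$, the equation $\beta_3 = \rho_3$ says that $w_1/w_0 = t_1/(\beta_3 - c_2)$. Substituting this into $\beta_2 = \rho_2$ gives \eqref{eq birational}. Thus $X$ is birational to
\[
\A^1 \times \{(G - c_1)(h - c_3) = t_4\}.
\]
The functions $G$ and $h$ are algebraically independent and defined over $\Q(c_2,t_1,t_2,t_3)$, so $(c_1,c_3)$ is a generic value. By Convention \ref{convention generic}, Lemma \ref{lem pencil} applies with $t = t_4$. It gives
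\begin{equation}
\label{eq final}
\Vol\, [X] = [X_1] + [X_2] - [X_{12}] \quad \text{in } \Z[\SB_k],
\end{equation}
where $X_1 = \{G = c_1\}$, $X_2 = \{h = c_3\}$ and $X_{12} = X_1 \cap X_2$.

Stable birational equivalence is unaffected by extensions of algebraically closed fields, and $\overline{k(t_4)}$ embeds in $k\pui{t_4}$. If the theorem were false, \eqref{eq final} would therefore be the class of a single variety. We show that $X_1$, $X_2$ and $X_{12}$ are irreducible, and that $[X_{12}]$ differs from both $[X_1]$ and $[X_2]$. Then $[X_{12}]$ has coefficient $-1$ in \eqref{eq final}, which completes the proof. For these assertions we may assume that $k$ is the algebraic closure of $k_0(t_1,t_2,t_3)$.

Since the values are generic, every component of $X_2$ and of $X_{12}$ dominates $W$ under $(\alpha, z, z')$. By Notation \ref{notation K}, the generic fibres of $X_2 \to W$ and $X_{12} \to W$ are stably birational over $k(W)$ to $E \times E'$ and to $J$, respectively. These are geometrically integral and geometrically unirational, so $X_2$ and $X_{12}$ are irreducible. The closure $\overline W \subset \P^9$ is a smooth hypersurface of degree $11$, with canonical bundle $\sO(1)$. In particular it is not uniruled, and the two maps to $W$ are maximal rationally connected fibrations.

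Adjoining $\sqrt\alpha$ and solving for one linear factor of $N_2$ in \eqref{eq Chatelet} shows that $X_1$ is irreducible and unirational. As $X_{12}$ dominates $W$, we get $[X_{12}] \neq [X_1]$.

Suppose that $[X_{12}] = [X_2]$. A stable birational equivalence respects maximal rationally connected fibrations, so it induces a birational self-map $\iota$ of $W_k$. Because $\overline W$ is canonically embedded, $\iota$ is a linear automorphism of $\overline W$. There are finitely many of these, so $\iota$ is defined over $k_0$ and gives an automorphism of the field $K$. Hence $J$ is stably birational over $k(W)$ to the base change of the $K$-variety $\iota^*(E \times E')$. The map $\nu$ is invariant under automorphisms of $K$, so $\nu[\iota^*(E \times E')] = 1$ by Lemma \ref{lem E}(1).

Finally, $k$ embeds over $k_0(t_1,t_2,t_3)$ in the algebraically closed subfield $k_0\pui{t_1}\pui{t_2}\pui{t_3}$ of $K_3$. So the field
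\[
k(W) = k \otimes_{k_0(t_1,t_2,t_3)} K(t_1,t_2,t_3)
\]
embeds in $K_3$ over $K(t_1,t_2,t_3)$. This contradicts Proposition \ref{prop J}, and so $[X_{12}] \neq [X_2]$.
\end{proof}

Theorems \ref{thm contractible} and \ref{thm irrational} together prove Theorem \ref{intro main}. Theorem \ref{intro many} is the following consequence.

\begin{cor}
\label{cor many}
Fix $c_1,c_2,c_3,t_1,t_2,t_3$, and let $t_4$ run through a transcendence basis of $\C$ over the field that they generate. For each $n \geq 34$, the resulting varieties $X \times \A^{n-34}$ are smooth, affine and $\A^1$-contractible. None of them is stably rational, and no two are stably birational.
\end{cor}

\begin{proof}
Given two distinct members $t_4$ and $t_4'$ of the basis, apply Theorem \ref{thm irrational} with $k$ the algebraic closure of $k_0(t_1,t_2,t_3,t_4')$.
\end{proof}

\begin{rmk}
We have made no attempt to minimize the dimension. The argument needs transcendental parameters, and it does not produce an example defined over $\overline\Q$.
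\end{rmk}

\begin{thebibliography}{99}

\bibitem{Am} S. A. Amitsur, \emph{Generic splitting fields of central simple algebras}, Ann. of Math. 62 (1955).

\bibitem{AD} A. Asok, B. Doran, \emph{On unipotent quotients and some $\A^1$-contractible smooth schemes}, Int. Math. Res. Pap. (2007); arXiv:math/0703137.

\bibitem{AM} A. Asok, F. Morel, \emph{Smooth varieties up to $\A^1$-homotopy and algebraic $h$-cobordisms}, Adv. Math. 227 (2011).

\bibitem{AO} A. Asok, P. A. {\O}stv{\ae}r, \emph{$\A^1$-homotopy theory and contractible varieties: a survey}, Lecture Notes in Math. 2292 (2021); arXiv:1903.07851.

\bibitem{Ba1} T. Bachmann, \emph{On the conservativity of the functor assigning to a motivic spectrum its motive}, Duke Math. J. 167 (2018).

\bibitem{Ba2} T. Bachmann, \emph{The zeroth $\P^1$-stable homotopy sheaf of a motivic space}, J. Inst. Math. Jussieu 22 (2023); arXiv:2003.12021.

\bibitem{BY} T. Bachmann, M. Yakerson, \emph{Towards conservativity of $\G_m$-stabilization}, Geom. Topol. 24 (2020).

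\bibitem{BM} B. J. Birch, J. R. Merriman, \emph{Finiteness theorems for binary forms with given discriminant}, Proc. London Math. Soc. 24 (1972).

\bibitem{Bo} M. V. Bondarko, \emph{On infinite effectivity of motivic spectra and the vanishing of their motives}, arXiv:1602.04477.

\bibitem{CTS1} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, \emph{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

\bibitem{CTS2} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, \emph{Principal homogeneous spaces under flasque tori: applications}, J. Algebra 106 (1987).

\bibitem{CTS3} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, \emph{La descente sur les vari\'et\'es rationnelles, II}, Duke Math. J. 54 (1987).

\bibitem{tDP} T. tom Dieck, T. Petrie, \emph{Contractible affine surfaces of Kodaira dimension one}, Japan. J. Math. 16 (1990).

\bibitem{DF} A. Dubouloz, J. Fasel, \emph{Families of $\A^1$-contractible affine threefolds}, Algebr. Geom. 5 (2018).

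\bibitem{DMO} A. Dubouloz, K. K. Madhavan Vijayalakshmi, P. A. {\O}stv{\ae}r, \emph{Relative $\A^1$-contractibility of smooth schemes}, arXiv:2605.07638.

\bibitem{DPO} A. Dubouloz, S. Pauli, P. A. {\O}stv{\ae}r, \emph{$\A^1$-contractibility of affine modifications}, Internat. J. Math. 30 (2019).

\bibitem{GLX} T. Gong, J. Liang, S. Xu, \emph{Retract rational complex varieties that are not stably rational}, arXiv:2612.20331.

\bibitem{GO} S. Gorchinskiy, D. Orlov, \emph{Geometric phantom categories}, Publ. Math. IH\'ES 117 (2013).

\bibitem{GS} R. V. Gurjar, A. R. Shastri, \emph{On the rationality of complex homology $2$-cells, I, II}, J. Math. Soc. Japan 41 (1989).

\bibitem{HY} A. Hoshi, A. Yamasaki, \emph{Rationality problem for algebraic tori}, Mem. Amer. Math. Soc. 248 (2017); arXiv:1210.4525.

\bibitem{KZ} S. Kaliman, M. Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups 4 (1999).

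\bibitem{KR} M. Koras, P. Russell, \emph{Contractible threefolds and $\C^*$-actions on $\C^3$}, J. Algebraic Geom. 6 (1997).

\bibitem{LL} M. Larsen, V. A. Lunts, \emph{Motivic measures and stable birational geometry}, Mosc. Math. J. 3 (2003).

\bibitem{LB} L. Le Bruyn, \emph{Generic norm one tori}, Nieuw Arch. Wisk. 13 (1995).

\bibitem{Mo1} F. Morel, \emph{The stable $\A^1$-connectivity theorems}, $K$-Theory 35 (2005).

\bibitem{Mo2} F. Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem{MV} F. Morel, V. Voevodsky, \emph{$\A^1$-homotopy theory of schemes}, Publ. Math. IH\'ES 90 (1999).

\bibitem{NS} J. Nicaise, E. Shinder, \emph{The motivic nearby fiber and degeneration of stable rationality}, Invent. Math. 217 (2019).

\bibitem{Qu} D. Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. 36 (1976).

\bibitem{Sa} J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. 327 (1981).

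\bibitem{Sh} E. Shinder, \emph{Variation of stable birational types of hypersurfaces}, with an appendix by C. Voisin, in: Recent developments in algebraic geometry, Cambridge Univ. Press, 2022.

\end{thebibliography}

\end{document}
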